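\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\en}{\mathbb{E}}
\newcommand{\kS}{\mathcal{S}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\vn}{\varnothing}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}

\title[Metastability near criticality]
{Metastability for the contact process at polynomial distance from criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the contact process on $\Z^d$, in any dimension, with an infection
rate at distance $\delta$ from the critical value. We prove a quantitative form
of the Bezuidenhout--Grimmett theorem: the supercritical process survives in a
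tube whose width is polynomial in $1/\delta$. The relaxation time is also
polynomial in $1/\delta$, on both sides of the transition. On a box of side $n$,
the extinction time therefore passes from the logarithmic to the exponential
regime within a polynomially small window. Above this window the density of
infected sites is asymptotic to the survival probability and, for $d\ge2$, the
normalized extinction time is asymptotically exponential. The last result comes
from a criterion valid for all finite connected graphs and all infection rates.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to show that metastability of the contact process on a
box of $\Z^d$ sets in at a distance from the critical value which is
polynomially small in the size of the box, whatever the dimension.

In the contact process $(\xi_t)_{t\ge0}$ with infection rate $\lambda>0$ on a
locally finite graph, $\xi_t$ is the set of infected vertices. Each of them
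recovers at rate $1$ and transmits the infection through each incident edge at
rate $\lambda$. We refer to Liggett's book \cite{L} for background. For the
process on $\Z^d$ started from the origin, let
$$\theta_\lambda(t)=\pp(\xi_t\ne\vn),\qquad
\rho(\lambda)=\lim_{t\to\infty}\theta_\lambda(t),\qquad
\lambda_c=\inf\{\lambda:\rho(\lambda)>0\}.$$
It is classical that $1/(2d)\le\lambda_c\le2$. Let $\tau_n$ be the extinction
time of the process on $\Lambda_n=\{1,\dots,n\}^d$ started from full occupancy.
For fixed $\lambda<\lambda_c$ it is of order $\log n$. For fixed
$\lambda>\lambda_c$ its logarithm is of order $n^d$, and $\tau_n/\en(\tau_n)$ is
asymptotically exponential, see \cite{CGOV,DL,DS,M1,M2} and
\cite[Section I.3]{L}.

This picture has guided the study of the process on random graphs
\cite{CD,MMVY,NNS}. In particular Can and Schapira \cite{CS}, whose paper is our
starting point, establish two forms of metastability on the configuration model
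with infinite mean degree: the density of infected sites stays close to a
constant for an exponential time, and the extinction time has an exponential
limit law. On such graphs the infection is stored in stars, and the size which a
star needs for this purpose is explicit. It is essentially a power of the
distance to the critical value, which there equals zero.

On the lattice itself much less is known. The role of the stars is played by the
blocks of Bezuidenhout and Grimmett \cite{BG1}. These are obtained by limiting
arguments which give no bound on their size as $\lambda\downarrow\lambda_c$,
although scaling theory predicts a power of $\lambda-\lambda_c$. In dimension one
planarity gives access to the critical region \cite{DST,DTT}, and in high
dimension the lace expansion describes its subcritical side \cite{Sa}. We know of
no published polynomial bound on the supercritical side when $d\ge2$. For
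comparison, in Bernoulli percolation Duminil-Copin, Kozma and Tassion \cite{DKT}
obtained the bound $\exp(C(p-p_c)^{-2})$ on the correlation length. See
\cite{G,P} for recent progress on that model at $p_c$.

Throughout the paper $c$ and $C$ denote positive constants which depend only on
$d$ and may change from line to line. Our first result is the following.

\begin{theo}\label{tbox}
For every $d\ge1$ there is $\kappa=\kappa(d)\in[1,\infty)$ such that the
following holds for all $n\ge2$ and all $\lambda>0$ with
$\delta:=|\lambda-\lambda_c|\in(0,1]$.
\begin{itemize}
\item[(i)] If $\lambda>\lambda_c$ and $n\ge C\delta^{-\kappa}$, then
$\en(\tau_n)\ge\exp\big(c(\delta^{\kappa}n)^d\big)$.
\item[(ii)] If $\lambda<\lambda_c$, then $\en(\tau_n)\le C\delta^{-\kappa}\log n$.
\end{itemize}
\end{theo}

Its counterpart in infinite volume says that the characteristic length and time
of the process diverge at most polynomially.

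\begin{theo}\label{tinf}
With the same notation:
\begin{itemize}
\item[(i)] if $\lambda>\lambda_c$ and $n\ge C\delta^{-\kappa}$, the contact
process on the tube $\Z\times\{1,\dots,n\}^{d-1}$ survives with positive
probability;
\item[(ii)] on both sides of $\lambda_c$, and for all $t\ge0$,
$$0\le\theta_\lambda(t)-\rho(\lambda)\le2\exp(-c\,\delta^{\kappa}t).$$
\end{itemize}
\end{theo}

By duality, (ii) also bounds the speed of convergence to the upper invariant
measure. The exponent $\kappa$ given by the proof is very large, and we do not
approach its conjectured values.

\medskip
We now comment on the proof. Since $\rho(\lambda)\ge c\delta$, the function
$\theta_\lambda$ is almost constant over a long range of times $[s,4T]$, with $T$
at most a power of $1/\delta$. The construction of \cite{BG1} restarts the
process from a fully infected cube, whose creation has a cost exponential in its
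volume. We restart instead from a typical cluster of age $s$. Such a cluster is
cheap. If we follow the descendants of one infected site, and pick another site
whenever they die, we obtain one after a time of order $s$, much shorter than its
lifetime $T$. The square root trick then lets us steer it, as in \cite{BG1}.

The difficulty is that we control where these clusters are at most times, but not
how far their infection paths travel in between. Our block events therefore have
no bounded range of dependence. We replace independence by an inequality of van
den Berg, H\"aggstr\"om and Kahn \cite{BHK}, which implies that the process
conditioned to miss a given set is still monotone. The restart procedure can then
be run conditionally on the failure of any number of distant blocks, and this
suffices for a contour argument.

\medskip
Our last theorem gives the two forms of metastability considered in \cite{CS},
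uniformly down to a polynomial distance from $\lambda_c$.

\begin{theo}\label{tmeta}
Consider the process on $\Lambda_n$ started from full occupancy, with infection
rate $\lambda_n\in[\lambda_c+n^{-1/(10\kappa)},\lambda_c+1]$.
\begin{itemize}
\item[(i)] If $n^{1/5}\le t_n\le\exp(n^{9d/10})$, then
$|\xi_{t_n}|/(\rho(\lambda_n)n^d)\to1$ in probability.
\item[(ii)] If $d\ge2$, then $\tau_n/\en(\tau_n)$ converges in law to the
exponential distribution with mean one.
\end{itemize}
\end{theo}

Part (ii) follows from Proposition \ref{pexp}. It gives the exponential law on
any sequence of connected graphs for which the logarithm of the mean extinction
time is much larger than both the diameter and the logarithm of the number of
edges. Earlier general criteria require a vertex of large degree
\cite[Proposition 6.2]{CS}, or an infection rate above the critical value of $\Z$
\cite{MMVY,SV}.

\medskip
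Section 2 contains the notation and two preliminary lemmas. In Section 3 we find
the time scale at which we work, and in Section 4 we carry out the block
construction at this scale. Theorems \ref{tbox} and \ref{tinf} are proved in
Section 5, and Theorem \ref{tmeta} in Section 6. The last section discusses some
extensions.

\section{Preliminaries}
\subsection{Graphical construction and notation}
Each vertex carries a Poisson process of recovery marks with rate $1$, and each
oriented edge a Poisson process of arrows with rate $\lambda$, all independent.
An infection path goes forward in time, may jump along arrows, and avoids
recovery marks. The process started from $A$ is the set $\xi^A_u$ of the $y$ such
that some infection path joins $A\times\{0\}$ to $(y,u)$. Thus
$\xi_u^{A\cup B}=\xi^A_u\cup\xi^B_u$, and increasing events are positively
correlated (Harris' inequality). Reversing time shows that on a graph with vertex
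set $V$, the sets $\xi^V_u$ and $\{x:\xi^x_u\neq\vn\}$ have the same law
(duality).

For $A\subset D\subset\Z^d$, we write $\pp_D^A$ for the law of the process on the
subgraph induced by $D$, started from $A$, and $\tau$ for its extinction time. We
omit $D$ when $D=\Z^d$, and $A$ when $A=\{0\}$. Initial sets are always finite.
We denote by $\|\cdot\|$ the supremum norm, and put $\|A\|=\max_{x\in A}\|x\|$,
with $\|\vn\|=0$. We often write $\theta$ for $\theta_\lambda$.

Assume that $\lambda\le3$, and set $C_0=45d$. The expected number of sequences of
$k$ consecutive arrows starting from a given site before time $u$ is
$(2d\lambda u)^k/k!$. Hence for every integer $k\ge C_0u$,
\begin{equation}\label{speed}
\pp(\text{some infection path from $(x,0)$ makes $k$ jumps by time }u)\le e^{-k}.
\end{equation}
In particular $\chi_\lambda(u):=\en|\xi_u|$ is at most $C(1+u)^d$. Additivity and
the Markov property also give
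\begin{equation}\label{submult}
\theta_\lambda(ku)\le\chi_\lambda(ku)\le\chi_\lambda(u)^k
\qquad\text{for all integers }k\ge1 .
\end{equation}

\subsection{The process conditioned to miss a set}
We use the following result, which is the directed version of
\cite[Theorem 1.3]{BHK}, see Section 3 of that paper. \emph{Open the edges of a
finite directed graph independently, with arbitrary probabilities. Fix a vertex
$o$ and a set $X$ of other vertices. Conditionally on the absence of an open path
from $o$ to $X$, any two increasing functions of the open cluster of $o$ are
positively correlated.}

\begin{lem}\label{ldom}
Let $B\subset A\subset D$ and $W\subset W'\subset\Z^d$. Let $v\ge1$ be an
integer, and $\kG$ an increasing event of $(\xi_0,\xi_1,\dots,\xi_v)$ with
$\pp_D^A(\kG,\,\xi_v\cap W=\vn)>0$. Then the law of $(\xi_0,\dots,\xi_v)$ under
$\pp^A_D(\,\cdot\mid\kG,\,\xi_v\cap W=\vn)$ stochastically dominates its law
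under $\pp^B_D(\,\cdot\mid\xi_v\cap W'=\vn)$.
\end{lem}

\begin{proof}
Start the process from $A$ or $B$ according to a fair coin. We claim that given
$\xi_v\cap W=\vn$, bounded increasing functions of $(\xi_0,\dots,\xi_v)$ are
positively correlated. Discretize time with mesh $1/k$. Open the edge from
$(x,u)$ to $(x,u+1/k)$ with probability $1-1/k$, and the edge from $(x,u)$ to
$(y,u+1/k)$ with probability $\lambda/k$ when $x$ and $y$ are neighbors in $D$.
Add a root $o$, joined to $B\times\{0\}$ by open edges. Join $o$ also, with
probability $1/2$, to an extra vertex which has open edges to $A\times\{0\}$.
Only finitely many vertices can be reached by time $v$, so the result of
\cite{BHK} applies. As $k\to\infty$ the sections of the cluster at times
$0,\dots,v$ converge in law to $(\xi_0,\dots,\xi_v)$. The convergence holds in
total variation, since the state space is countable. This proves the claim.

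If $A\ne B$, the event $\{\xi_0\supset A\}$ is increasing and determines the
coin. So $\pp^A_D(\,\cdot\mid\xi_v\cap W=\vn)$ dominates
$\pp^B_D(\,\cdot\mid\xi_v\cap W=\vn)$. By the claim for a deterministic initial
set, conditioning the first law on the increasing event $\kG$ raises it, and
conditioning the second on the decreasing event $\{\xi_v\cap W'=\vn\}$ lowers it.
\end{proof}

\subsection{A preliminary estimate on the survival probability}
The next lemma is a finite time version of an argument of Swart \cite{Sw}.

\begin{lem}\label{lswart}
There is $C_1=C_1(d)$ such that the following holds for $t\ge1$ and
$\lambda,\delta>0$ with $\lambda+\delta\le3$. If $\chi_\lambda(u)\ge1/2$ for all
$u\le C_1t^{d+1}$, then $\theta_{\lambda+\delta}(t)\ge\delta/24$.
\end{lem}

\begin{proof}
Put $S=C_1t^{d+1}$ and $Z=\int_0^\infty e^{-u/S}\chi_\lambda(u)\,du\ge S/4$. For
the process with rate $\lambda$, define
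$$g(A)=\frac1Z\int_0^\infty e^{-u/S}\,\en^A|\xi_u|\,du .$$
Then $g(\vn)=0$, $g(\{x\})=1$ and $0\le g(A\cup\{x\})-g(A)\le1$. Let
$$b(A)=\sum_{x\in A,\ y\sim x}\big(g(A\cup\{y\})-g(A)\big),\qquad
r(A)=\sum_{x\in A}\big(g(A)-g(A\setminus\{x\})\big).$$
The backward equation gives $\lambda b(A)-r(A)=g(A)/S-|A|/Z\ge-4|A|/S$.

Let $\gamma=\delta/6$ and $f=1-e^{-\gamma g}$, and let $\mathcal L$ be the
generator of the process with rate $\lambda+\delta$. For $0\le z\le\gamma$ we
have $1-e^{-z}\ge(1-\gamma)z$ and $e^z-1\le(1+\gamma)z$. Moreover
$(\lambda+\delta)(1-\gamma)\ge\lambda(1+\gamma)$. Therefore
$$\mathcal Lf(A)\ge\gamma e^{-\gamma g(A)}
\big[(\lambda+\delta)(1-\gamma)b(A)-(1+\gamma)r(A)\big]\ge-\frac{8\gamma|A|}S .$$
As $f(A)\le{\bf 1}(A\ne\vn)$ and $f(\{0\})\ge\gamma/2$, Dynkin's formula yields
$$\theta_{\lambda+\delta}(t)\ge\frac\gamma2-\frac{8\gamma}S\int_0^t
\chi_{\lambda+\delta}(u)\,du\ge\frac\gamma4,$$
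provided that $C_1$ is large enough.
\end{proof}

By \eqref{submult}, $\chi_\lambda\ge1$ when $\lambda>\lambda_c$. Applying the
lemma at $\lambda_c+\delta/2$, we recover the linear lower bound of \cite{BG2}:
\begin{equation}\label{mf}
\rho(\lambda_c+\delta)\ge\delta/48\qquad\text{for }0<\delta\le1 .
\end{equation}

\section{Existence of a regular scale}
In this section and the next one, $\lambda\in[1/(4d),3]$, and sums over times run
over nonnegative integers. Set
$$c_0=2^{-d-9},\qquad c_1=\frac{c_0}{d\,2^{d+3}},\qquad c_2=\frac{c_1}2 .$$
We first define the distance which the process typically covers. For an integer
$u\ge2$, let $L(u)$ be the largest integer $y\ge1$ such that
\begin{equation}\label{defL}
\sum_{i<a}\pp(\|\xi_i\|\ge y)\ge c_0\sum_{i<a}\theta(i)
\qquad\text{for some }a\in\{1,\dots,u\}.
\end{equation}
This holds for $y=1$ and $a=2$, because
$\pp(\|\xi_1\|\ge1)\ge(1-e^{-\lambda})e^{-2}\ge2c_0$. It fails for $y\ge C_0u$ by
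\eqref{speed}. So $L$ is well defined and nondecreasing, and $1\le L(u)<C_0u$.

Next we fix some parameters, all depending on $d$ only. The first is a large
power of two $m\ge2d/c_2$, whose value is chosen in the proof of Lemma
\ref{lcells}. Put
$$\beta=e^{-c_2m/8},\qquad\eta=\frac{\beta}{24m^2},$$
and assume that $\beta\le1/4$. Let $Q$ be a power of two with
$Q\ge2^{d+8}/(c_1\eta)$. Finally let $s_0\ge4$ be such that
\begin{equation}\label{s0}
e^{-u}\le2^{-d-3}/u\quad\text{and}\quad(2C_0u+1)^de^{-u}\le\beta
\qquad\text{for all }u\ge s_0 .
\end{equation}
We say that a power of two $s\ge s_0$ is a {\bf regular scale} if, with $t=Qs$
and $T=8mt$,
\begin{align}
&\theta(4T)\ge(1-\eta^{2^d+1})\,\theta(s),\label{ra}\\
&\theta(s)\ge1/s\quad\text{and}\quad\sum_{i<s}\theta(i)\le4s\,\theta(s),\label{rb}\\
&L(4T)\le(32m)^{1+1/(2d)}L(t).\label{rc}
\end{align}

\begin{lem}\label{lscale}
There are $\varepsilon\in(0,1)$ and $N_0$, depending only on $d$, such that if
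$\theta(N)\ge N^{-\varepsilon}$ for some $N\ge N_0$, then there is a regular
scale with $4T\le N$.
\end{lem}

\begin{proof}
Write $32m=2^p$, $32mQ=2^q$, $b=1+1/(2d)$ and $J=\lfloor\log_2N\rfloor$. Choose
$\alpha\in(0,1/2]$ with $2^{-\alpha q}\ge1-\eta^{2^d+1}$, and put
$\varepsilon=\alpha(1-1/b)/2$. Let $f(j)=-\log_2\theta(2^j)$ for $j\ge0$, and
$f(-1)=0$. This function is nondecreasing, and $f(J)\le\varepsilon(J+1)$.

Call $j\in\{0,\dots,J\}$ \emph{steep} if $f(j)-f(i)>\alpha(j-i)$ for some
$i\in[-1,j)$. We count the steep indices as in the rising sun lemma. Take the
largest one, $j$, with a corresponding interval $(i,j]$, then the largest steep
index not exceeding $i$, and so on. These intervals are disjoint and cover all
steep indices. So there are at most $\varepsilon(J+1)/\alpha$ of them.

Call $j\in\{p+1,\dots,J\}$ \emph{wide} if $L(2^j)>2^{pb}L(2^{j-p})$. The
nonnegative numbers $\log_2L(2^j)-\log_2L(2^{j-p})$ add up to at most
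$p\log_2L(2^J)$. So there are at most $(J+\log_2C_0)/b$ wide indices.

Since $\varepsilon/\alpha+1/b<1$, for large $N$ there is $j\le J$ which is
neither steep nor wide, and such that $s:=2^{j-q}\ge s_0$. Then $4T=2^j$, and
\eqref{ra} and \eqref{rc} hold. As $2^{\alpha q}\le1.1$, we also have
$$2^{-f(i)}\le1.1\,(s/2^i)^{1/2}\,\theta(s)\qquad\text{for }-1\le i\le j-q .$$
Taking $i=-1$ gives $\theta(s)\ge1/s$. Finally
\[\sum_{i<s}\theta(i)\le1+\sum_{0\le i<j-q}2^i\theta(2^i)
\le\Big(1+\frac{1.1}{\sqrt2-1}\Big)s\,\theta(s)\le4s\,\theta(s).\qedhere\]
\end{proof}

\section{Contact process at a regular scale}
In this section we assume that there is a regular scale $s$, and we keep the
notation $t=Qs$ and $T=8mt$. Set
$$L=L(t),\qquad\ell=\lfloor c_2m/(2d)\rfloor\,L,\qquad R=L(4T).$$
Then $1\le\ell\le C_0T$ and $R\le4C_0T$. By \eqref{rc},
\begin{equation}\label{ratio}
R/\ell\le Cm^{1/(2d)},\qquad\text{with $C$ independent of }m .
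\end{equation}
We say that $x$ is {\bf interior} to $D$ if $D$ contains all the sites within
distance $9C_0T$ of $x$. For $M\in\{1,2,\dots,\infty\}$, we say that $x$ is
{\bf $M$-deep} in $D$ if there is a self-avoiding path in $\Z^d$, containing $0$
and having $M$ vertices, such that $x+\ell z$ is interior to $D$ for each vertex
$z$ of the path. For $M=\infty$ the path is required to be doubly infinite. The
goal of this section is the following result.

\begin{prop}\label{pmain}
There is $M_0=M_0(d)$ such that the following holds for all $D\subset\Z^d$ and
$M_0\le M\le\infty$.
\begin{itemize}
\item[(i)] If $x$ is $M$-deep in $D$, then $\pp^x_D(\tau\ge2^MT)\ge1/(2T)$.
\item[(ii)] If $u\ge1$ and all the sites within distance $C_0u$ of $x$ are
$M$-deep in $D$, then
$$\pp^x_D(u<\tau<2^M)\le2e^{-cu/T^2}+Cu\,e^{-M/2}.$$
\end{itemize}
\end{prop}

Until Subsection \ref{ssproof}, all times are integers.

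\subsection{Restarting the process}
Let $\Or=\{x\in\Z^d:x_i\ge0\text{ for all }i\}$. The letter $\sigma$ stands for
any of the $2^d$ maps which change the signs of some coordinates. These maps act
on sets and on events. For an event $\kE$, let $\kS(\kE)$ be the family of
nonempty finite sets $B$ with $\pp^B(\kE)\ge1-\eta$.

\begin{lem}\label{lroot}
Let $\kE$ be an increasing event such that
$\{\xi_{3T}\ne\vn\}\subset\bigcup_\sigma\sigma\kE$. Then
$\pp(\xi_s\in\kS(\kE))\ge2^{-d-1}\theta(s)$.
\end{lem}

\begin{proof}
By \eqref{ra}, $\theta(s)-\theta(s+3T)\le\eta^{2^d+1}\theta(s)$. By Markov's
inequality, with probability at least $(1-\eta)\theta(s)$ the set $B=\xi_s$ is
nonempty and satisfies $\pp^B(\xi_{3T}=\vn)\le\eta^{2^d}$. For such a set,
Harris' inequality gives $\prod_\sigma(1-\pp^B(\sigma\kE))\le\eta^{2^d}$. Hence
$\sigma B\in\kS(\kE)$ for some $\sigma$. The lemma follows, since $\xi_s$ and
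$\sigma\xi_s$ have the same law.
\end{proof}

The next lemma is the main tool. It says that a process which spends enough time
in a region $I$ later hits a target $Z$, even when it is conditioned to miss a
set $W$.

\begin{lem}\label{lrestart}
Let $D,I,W,Z\subset\Z^d$, $v\ge s$, $J\subset\{0,\dots,v-s\}$ and $k,\gamma>0$.
Assume that for each $x\in I\cap D$ and $u\in J$ there are a set $W'\supset W$
and a family $\kS$ of nonempty finite subsets of $D$ such that
$\pp^x_D(\xi_s\in\kS)\ge2^{-d-3}\theta(s)$ and, for all $B\in\kS$,
$$\pp_D^B(\xi_{v-u-s}\cap W'=\vn)\ge\tfrac12,\qquad
\pp_D^B(\xi_{v-u-s}\cap(W'\cup Z)=\vn)\le\gamma .$$
Let $\kG$ be an increasing event of $(\xi_0,\dots,\xi_v)$ on which $\xi_u$ meets
$I$ for at least $k$ times $u\in J$. Then for every $A\subset D$,
$$\pp^A_D\big(\kG,\ \xi_v\cap(W\cup Z)=\vn\big)\le
\Big(2\gamma+\frac{2^{d+6}s}k\Big)\,\pp^A_D\big(\kG,\ \xi_v\cap W=\vn\big).$$
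\end{lem}

\begin{proof}
We may assume that the last probability is positive. We construct step by step a
sequence $(\xi_u)_{u\le v}$ with law
$\pp^A_D(\,\cdot\mid\kG,\,\xi_v\cap W=\vn)$, together with a succession of
\emph{attempts} $\zeta$ contained in it.

Whenever $u\in J$, $\xi_u\cap I\ne\vn$ and no attempt is running, we pick
$x\in\xi_u\cap I$ and start an attempt with $\zeta_u=\{x\}$. It uses the set $W'$
and the family $\kS$ attached to $(x,u)$. Suppose that it is running at time
$w<v$, with $\zeta_w\subset\xi_w$. Given the past, $\xi_{w+1}$ has to follow the
law of $\xi_1$ under $\pp_D^{\xi_w}(\,\cdot\mid\kG',\,\xi_{v-w}\cap W=\vn)$,
where $\kG'$ is the increasing event obtained from $\kG$ by fixing
$\xi_0,\dots,\xi_w$. We give $\zeta_{w+1}$ the law of $\xi_1$ under
$\pp_D^{\zeta_w}(\,\cdot\mid\xi_{v-w}\cap W'=\vn)$. By Lemma \ref{ldom} and
Strassen's theorem, the two can be coupled so that
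$\zeta_{w+1}\subset\xi_{w+1}$.

The attempt \emph{fails}, and stops running, as soon as $\zeta$ is empty at a
time $w\le u+s$, or at time $u+s$ if $\zeta_{u+s}\notin\kS$. A new attempt may
start at that same time. Otherwise the attempt \emph{succeeds} and runs until
time $v$.

Given everything up to its starting time, an attempt evolves according to
$\pp^x_D(\,\cdot\mid\xi_{v-u}\cap W'=\vn)$. So it succeeds with probability at
least
$$\pp^x_D(\xi_s\in\kS,\ \xi_{v-u}\cap W'=\vn)\ge2^{-d-4}\theta(s),$$
and the expected number of attempts is at most $2^{d+4}/\theta(s)$. Define the
\emph{duration} of an attempt as the number of $i\in\{0,\dots,s-1\}$ with
$\zeta_{u+i}\ne\vn$. By Harris' inequality and \eqref{rb}, its conditional mean
is at most $\sum_{i<s}\theta(i)\le4s\theta(s)$. Thus the sum of the durations has
mean at most $2^{d+6}s$.

If no attempt succeeds, each time $u\in J$ with $\xi_u\cap I\neq\vn$ is counted
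in some duration, and the sum is at least $k$. This has probability at most
$2^{d+6}s/k$. If an attempt succeeds, with $\zeta_{u+s}=B$, the conditional
probability that $\zeta_v$ misses $Z$ is
$$\frac{\pp_D^B(\xi_{v-u-s}\cap(W'\cup Z)=\vn)}{\pp_D^B(\xi_{v-u-s}\cap W'=\vn)}
\le2\gamma .$$
Since $\zeta_v\subset\xi_v$, the lemma is proved.
\end{proof}

\subsection{Moving along the diagonal}
Here $D=\Z^d$. For $y\in\Z^d$, let $U(y)$ be the number of times $u\in[0,2t)$ at
which $\xi_u$ meets $y+\Or$, and $U'(y)$ the number of such times in $[0,t)$. We
show that the process rarely leaves an orthant, and has a fixed chance of
advancing by $L$. Let $e_1,\dots,e_d$ be the standard basis.

\begin{lem}\label{lstep}
For all $A$, all $y\in\Z^d$ and all $i\le d$:
\begin{itemize}
\item[(i)] $\pp^A(U(y)\ge c_1t,\ \xi_v\cap(y+\Or)=\vn)\le3\eta$ for
$3t\le v\le3T$;
\item[(ii)] $\pp^A(U'(y)\ge t/2,\ U(y+Le_i)<c_1t)\le1-c_2$.
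\end{itemize}
\end{lem}

\begin{proof}
For (i), apply Lemma \ref{lrestart} with $I=Z=y+\Or$, $W=W'=\vn$, $J=[0,2t)$,
$k=c_1t$ and $\gamma=\eta$. For $\kS$ take the translates by $x$ of the sets in
$\kS(\{\xi_{v-u-s}\cap\Or\ne\vn\})$. The assumptions hold by Lemma \ref{lroot},
since $x+\Or\subset y+\Or$. Moreover $2^{d+6}s/k\le\eta$ by the choice of $Q$.

For (ii), let $a\le t$ realize \eqref{defL} for the value $L$. Every site of norm
at least $L$ lies in one of the $d2^d$ sets $\sigma(Le_j+\Or)$. So by symmetry
\begin{equation}\label{reward}
\sum_{j<a}\pp\big(\xi_j\cap(Le_i+\Or)\ne\vn\big)\ge8c_1\sum_{j<a}\theta(j).
\end{equation}
We make attempts again, now directly in the graphical construction. Whenever
$u<t$, $\xi_u$ meets $y+\Or$ and no attempt is running, pick a site $x$ in this
intersection. Follow the descendants of $(x,u)$ until they die or until time
$u+a$. The duration of the attempt is the number of times in $[u,u+a)$ at which
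there are descendants. Its reward is the number of those times at which one of
them lies in $x+Le_i+\Or$.

Attempts start at stopping times, so by \eqref{reward} the mean total reward is
at least $8c_1$ times the mean total duration. The total duration is at least
$U'(y)$, and the total reward is at most $U(y+Le_i)$. Hence
$\en^AU(y+Le_i)\ge8c_1\en^AU'(y)$. If $\pp^A(U'(y)\ge t/2)\le1/2$, there is
nothing to prove. Otherwise $\en^AU(y+Le_i)\ge2c_1t$. As $U\le2t$, this gives
$\pp^A(U(y+Le_i)\ge c_1t)\ge c_1/2=c_2$.
\end{proof}

Let $\kS_0=\kS(\{U(0)\ge c_1t\})$. A process which is alive at time $3T$ meets
one of the orthants $\sigma\Or$ at least $2^{1-d}t$ times before time $2t$. So
Lemma \ref{lroot} gives
\begin{equation}\label{S0}
\pp(\xi_s\in\kS_0)\ge2^{-d-1}\theta(s).
\end{equation}

\begin{lem}\label{ldiag}
If $B\in\kS_0$ and $T-s\le v\le3T$, then
$\pp^B(\xi_v\cap[\ell,\infty)^d=\vn)\le2\beta$.
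\end{lem}

\begin{proof}
Let $U_j$ and $U'_j$ be the analogues of $U$ and $U'$ for the process shifted in
time by $3jt$. Put $y_1=0$. For $j=1,\dots,m$, let $y_j^+$ be obtained by adding
$L$ to the first among the smallest coordinates of $y_j$. If
$U_j(y_j^+)\ge c_1t$, we say that step $j$ is a \emph{move} and set
$y_{j+1}=y_j^+$. Otherwise we set $y_{j+1}=y_j$. Note that $y_j$ and $y_j^+$ are
known at time $3jt$.

We claim that for $j\le m+1$ and $3jt\le w\le3T$,
\begin{equation}\label{stay}
\pp^B(\xi_w\cap(y_j+\Or)=\vn)\le\eta+3j\eta\le4(m+1)\eta .
\end{equation}
Indeed $U(0)\ge c_1t$ outside an event of probability at most $\eta$. If this
holds and $\xi_w$ misses $y_j+\Or$, then either $\xi_w$ misses $\Or$, or some
step $h<j$ is a move and $\xi_w$ misses $y_h^++\Or$. Each of these $j$ events has
probability at most $3\eta$, by Lemma \ref{lstep} (i) and the Markov property.

Say that step $j$ is \emph{lost} if $U_j'(y_j)<t/2$. By \eqref{stay} and Markov's
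inequality, this has probability at most $8(m+1)\eta$. By Lemma \ref{lstep} (ii),
given the past, each step is lost or is a move with probability at least $c_2$.
By the Chernoff bound, at least $c_2m/2$ steps are of one of these two kinds,
outside an event of probability $e^{-c_2m/8}=\beta$. If in addition no step is
lost, all the coordinates of $y_{m+1}$ are at least $\ell$. Since
$3(m+1)t\le T-s$, we can use \eqref{stay} once more. The probability in the
statement is thus at most $\beta+(8m+4)(m+1)\eta\le2\beta$.
\end{proof}

\subsection{Cells and defects}
For $z\in\Z^d$, let $I_z=\ell z+[-R,R]^d$. These cells may overlap. For $j\ge0$,
we say that $(z,j)$ is {\bf occupied} if $\xi_u$ meets $I_z$ for at least $T/2$
times $u\in[2jT,(2j+1)T)$. For $j\ge1$, we say that $(z,j)$ is a {\bf defect} if
it is not occupied, while $(z',j-1)$ is occupied for some $z'$ with
$\|z'-z\|\le1$.

The maximality of $R=L(4T)$ and \eqref{rb} give
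\begin{equation}\label{conf}
\sum_{a<4T}\pp(\|\xi_a\|>R)\le c_0\sum_{a<4T}\theta(a)\le8c_0T\theta(s).
\end{equation}

\begin{lem}\label{lcells}
One can choose $m=m(d)$ so that the following holds. Let $A\subset D\subset\Z^d$,
and let $\Gamma$ be a finite set of pairs $(z,j)$ with $j\ge1$ and $\ell z$
interior to $D$. Then
$$\pp^A_D(\text{all the elements of $\Gamma$ are defects})\le12^{-8|\Gamma|}.$$
\end{lem}

\begin{proof}
Call $a\in(T,3T)$ a \emph{good age} if $\pp(\|\xi_a\|>R)\le2^{-d-4}\theta(s)$. By
\eqref{conf}, at most $T/4$ ages are not good. For a good age $a$, let $\kS_a$ be
the family of $B\in\kS_0$ such that $\|B\|\le C_0T$ and
$\pp^B(\|\xi_{a-s}\|>R)\le1/4$. By \eqref{S0} and Markov's inequality, $\xi_s$
belongs to $\kS_0$ and satisfies the last condition with probability at least
$2^{-d-2}\theta(s)$.

\smallskip
\emph{One cell.} Fix $v\in[2T,3T)$ and $z$ with $\ell z$ interior to $D$. Put
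$I^+_z=\ell z+[-R-\ell,R+\ell]^d$, and let $\kG_z$ be the event that $\xi_u$
meets $I_z^+$ for at least $T/2$ times $u\in[0,T)$. It is increasing, and it
occurs if $(z,1)$ is a defect. Say that $z'$ is \emph{far} from $z$ if
$\ell\|z'-z\|>3R+\ell$. Let $W$ be a union of cells $I_{z'}$ with $z'$ far from
$z$, and let $\kG\subset\kG_z$ be an increasing event of $(\xi_0,\dots,\xi_v)$.
We claim that
\begin{equation}\label{onecell}
\pp^A_D\big(\kG,\ \xi_v\cap(W\cup I_z)=\vn\big)
\le7\beta\ \pp^A_D\big(\kG,\ \xi_v\cap W=\vn\big).
\end{equation}

We apply Lemma \ref{lrestart} with $I=I_z^+$, $Z=I_z$, $k=T/4$, and $J$ the set
of $u\in[0,T)$ such that $v-u$ is a good age. Given $x\in I$ and $u\in J$, let
$\sigma$ change the signs of the coordinates $i$ with $x_i>\ell z_i$. Then
\begin{equation}\label{aim}
x+\sigma[\ell,R]^d\subset I_z .
\end{equation}
Take $\kS=\{x+\sigma B:B\in\kS_{v-u}\}$ and $W'=\{y:\|y-x\|>R\}$. This set
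contains $W$, by the definition of far points.

If no path from $x$ makes $C_0T$ jumps by time $s$, the processes on $D$ and on
$\Z^d$ agree at that time and stay within distance $C_0T$ of $x$. So by
\eqref{speed}, \eqref{s0} and \eqref{rb},
$$\pp^x_D(\xi_s\in\kS)\ge2^{-d-2}\theta(s)-e^{-T}\ge2^{-d-3}\theta(s).$$
A set $B\in\kS$ lies within distance $6C_0T$ of $\ell z$. Hence the processes on
$D$ and on $\Z^d$ started from $B$ agree until time $3T$, outside an event of
probability at most $(2C_0T+1)^de^{-T}\le\beta$. On $\Z^d$, the set
$\xi^B_{v-u-s}$ misses $W'$ with probability at least $3/4$. If it misses
$W'\cup I_z$, then by \eqref{aim} it misses $x+\sigma[\ell,\infty)^d$, which has
probability at most $2\beta$ by Lemma \ref{ldiag}. So the assumptions of Lemma
\ref{lrestart} hold with $\gamma=3\beta$. As $2^{d+8}s/T\le\beta$, we get
\eqref{onecell}.

\smallskip
\emph{One level.} Suppose that $\Gamma=\kK\times\{1\}$, with $\kK\neq\vn$. By
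\eqref{ratio}, at most $K:=C\sqrt m$ points are not far from a given one, where
$C$ does not depend on $m$. So $\kK$ has a subset $\kK'$ of $q\ge|\kK|/K$
pairwise far points. Let $\kG=\bigcap_{z\in\kK'}\kG_z$.

If all the elements of $\Gamma$ are defects, then $\kG$ occurs, and each cell
$I_z$ with $z\in\kK'$ is missed by $\xi_v$ for at least half of the times
$v\in[2T,3T)$. Then for at least a third of these times, at least $q/4$ of these
cells are missed. For a given $v$ and $r$ given cells, $r$ successive uses of
\eqref{onecell} show that the probability that $\kG$ occurs and $\xi_v$ misses
all of them is at most $(7\beta)^r$. Summing over the subsets of $\kK'$, we find
$$\pp^A_D(\text{all the elements of $\Gamma$ are defects})
\le3\cdot2^q(7\beta)^{q/4}\le\big(6(7\beta)^{1/4}\big)^{|\Gamma|/K},$$
as soon as $6(7\beta)^{1/4}<1$. Now $\beta=e^{-c_2m/8}$ and $K=C\sqrt m$. So we
can fix $m$ so large that this bound is at most $12^{-16|\Gamma|}$.

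\smallskip
\emph{Several levels.} The defects of level $j$ depend only on the process during
$[2(j-1)T,(2j+1)T)$. These intervals are disjoint for levels of the same parity,
and one parity class contains at least half of $\Gamma$. The bound for one level
is uniform in the initial set, so the Markov property completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pmain}}\label{ssproof}
Let $x$ be $M$-deep in $D$. By translation we may assume that $x=0$. If
$M=\infty$, let $(z_k)_{k\in\Z}$ be the path in the definition of depth. If
$M<\infty$, let $(z_k)_{k\in\Z}$ run back and forth along this path, repeating
each endpoint. This sequence has period $2M$ and takes each value twice per
period. In both cases we index it so that $z_0=0$.

We use the notions of the previous subsection for the shifted process
$(\xi_{s+u})_{u\ge0}$. Consider the sites $(k,j)$ with $j\ge0$ and $k+j$ even,
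and call $(k,j)$ \emph{closed} if $j\ge1$ and $(z_k,j)$ is a defect. Let $\kC$ be
the set of sites which can be reached from $(0,0)$ by steps $(\pm1,1)$ without
visiting a closed site. Let $H\le\infty$ be the supremum of their levels $j$. If
$(z_0,0)$ is occupied, then by induction $(z_k,j)$ is occupied for all
$(k,j)\in\kC$, and so $\tau\ge2HT$.

We claim that for all integers $h\ge0$,
\begin{equation}\label{peierls}
\pp^x_D(h\le H\le2^M,\ H<\infty\mid\xi_s)\le4^{-h}/100+Ce^{-M/2}.
\end{equation}
This is the contour argument of \cite[Section 10]{D}. Suppose that $\kC$ is
finite. Attach to each $(k,j)\in\kC$ the square with corners $(k\pm1,j)$ and
$(k,j\pm1)$, and follow the outer boundary of the union of these squares
counterclockwise. This gives a circuit through $(0,-1)$ made of $r\ge2H+4$
diagonal segments, half of which go to the left. The square just above such a
segment is centered at a closed site, and each site arises in this way at most
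twice.

If $r\le M$, we obtain at least $r/4$ closed sites, whose first coordinates lie
within one period. They give at least $r/8$ distinct defects. There are at most
$3^r$ circuits of length $r$, so by Lemma \ref{lcells} this length has
probability at most $4^{-r}$. Summing over $r\ge2h+4$ gives the first term of
\eqref{peierls}.

If $r>M$, some arc of $M$ consecutive segments has at least $M/2$ segments going
to the left. It gives at least $M/8$ distinct defects. When $H\le2^M$, there are
at most $2M(2^M+3)\cdot4\cdot3^{M-1}$ such arcs, up to translation by the period.
Each of them has probability at most $12^{-M}$. This gives the second term.

\smallskip
We now prove (i). On $\Z^d$, \eqref{ra} and \eqref{conf} give
$$\sum_{u<T}\pp(\xi_s\ne\vn,\ \xi_{s+u}\cap I_0=\vn)\le(\eta+8c_0)T\theta(s)
\le T\theta(s)/64 .$$
So $(z_0,0)$ is occupied with probability at least $31\theta(s)/32$. On $D$ we
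lose at most $e^{-T}\le\theta(s)/16$, by \eqref{speed}. If $M_0$ is large, the
right side of \eqref{peierls} is at most $1/4$. Therefore, with probability at
least $\theta(s)/2\ge1/(2T)$, the pair $(z_0,0)$ is occupied and $H\ge2^M$. This
proves (i).

\smallskip
For (ii), call the above construction a \emph{trial} from $x$, and define its
failure time $F$ as follows. If $(z_0,0)$ is not occupied, $F=2T$. If it is
occupied and $H$ is finite and at most $M$, then $F=(2H+4)T$. Otherwise
$F=\infty$. This is a stopping time, and $\pp^x_D(F=\infty)\ge1/(2T)$. Moreover
$\pp^x_D(kT\le F<\infty)\le Ce^{-k/4}$ for all $k$, by \eqref{peierls} and since
this probability vanishes for $k>2M+4$. Thus for $a=c/T^2$ with $c$ small,
\begin{equation}\label{mgf}
\en^x_D\big[e^{aF}{\bf 1}(F<\infty)\big]\le1-\frac1{2T}+CaT\le1 .
\end{equation}

Make a trial from $x$. Each time a trial fails, make a new one from an infected
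$M$-deep site, using only the descendants of that site. Stop if there is no such
site. Let $F_1,F_2,\dots$ be the failure times, each counted from the start of
its trial. By \eqref{mgf}, the products
$\prod_{i\le k}e^{aF_i}{\bf 1}(F_i<\infty)$ form a supermartingale. So with
probability at least $1-e^{-au}$, no finite sum $F_1+\dots+F_k$ exceeds $u$. By
\eqref{speed}, with probability at least $1-e^{-u}$, all the sites infected by
time $u$ are $M$-deep.

If both events occur and $\tau>u$, some trial started by time $u$ never fails. If
$M=\infty$, then $\tau=\infty$. If $M<\infty$ and $\tau<2^M$, this trial has
$M<H\le2^M$. At most $u+1$ trials start by time $u$, so by \eqref{peierls} the
last event has probability at most $Cu\,e^{-M/2}$. This proves (ii).
\hfill$\square$

\section{Proof of Theorems \ref{tbox} and \ref{tinf}}
With $\varepsilon$ and $N_0$ as in Lemma \ref{lscale}, set
$$\kappa=(d+1)/\varepsilon,\qquad
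N=\max\big(N_0,(48/\delta)^{1/\varepsilon}\big).$$
Then $\delta/48\ge N^{-\varepsilon}$ and $N^2\le N^{d+1}\le C\delta^{-\kappa}$.

\subsection{Case $\lambda>\lambda_c$}\label{sssuper}
By \eqref{mf}, $\theta_\lambda(N)\ge N^{-\varepsilon}$. So there is a regular
scale with $T\le N$, and Proposition \ref{pmain} applies.

If $n>18C_0N$, the tube $\Z\times\{1,\dots,n\}^{d-1}$ contains an $\infty$-deep
site. Part (i) of the proposition then gives Theorem \ref{tinf} (i). Every site
is $\infty$-deep in $\Z^d$, so Part (ii) gives
$$\theta_\lambda(u)-\rho(\lambda)=\pp(u<\tau<\infty)\le2e^{-cu/N^2}$$
for $u\ge1$. This is Theorem \ref{tinf} (ii), which is trivial for $u<1$.

Now let $n\ge40C_0N$, and let $x$ be interior to $\Lambda_n$. The points $z$ such
that $x+\ell z$ is interior to $\Lambda_n$ form a rectangular box containing $0$.
Each of its sides has at least
$\lfloor(n-18C_0T)/\ell\rfloor\ge n/(2C_0N)$ points. Such a box has a Hamiltonian
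path. Hence
\begin{equation}\label{deep}
\text{every site interior to $\Lambda_n$ is $M$-deep, with }
M=\big\lceil(n/(2C_0N))^d\big\rceil .
\end{equation}
If $n\ge C\delta^{-\kappa}$ with $C$ large, then $M\ge\max(M_0,2)$. Proposition
\ref{pmain} (i) gives $\en(\tau_n)\ge2^{M-1}$, and Theorem \ref{tbox} (i)
follows.

\subsection{Case $\lambda<\lambda_c$}
By monotonicity in $\lambda$ we may assume that $\delta\le1/(4d)$, so that
$\lambda\ge1/(4d)$. Suppose that $\chi_\lambda(u)\ge1/2$ for all
$u\le C_1N^{d+1}$. By Lemma \ref{lswart},
$\theta_{\lambda+\delta/2}(N)\ge\delta/48\ge N^{-\varepsilon}$. Lemma
\ref{lscale} and Proposition \ref{pmain} (i) then show that the process with rate
$\lambda+\delta/2<\lambda_c$ survives, which is absurd.

So $\chi_\lambda(u)<1/2$ for some $u\le C\delta^{-\kappa}$. By \eqref{submult},
$\theta_\lambda(t)\le2^{-\lfloor t/u\rfloor}$ for all $t\ge0$, which is Theorem
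\ref{tinf} (ii). Finally $\pp(\tau_n>t)\le\min(1,n^d\theta_\lambda(t))$, and
integrating over $t$ gives Theorem \ref{tbox} (ii). \hfill$\square$

\section{Proof of Theorem \ref{tmeta}}
We keep the notation of Subsection \ref{sssuper}, with $\lambda=\lambda_n$ and
$\rho=\rho(\lambda_n)$. By assumption, \eqref{mf} and \eqref{deep},
$$T\le N\le Cn^{1/20},\qquad M\ge cn^{19d/20},\qquad\rho\ge cn^{-1/10}.$$

We start with (i). Let $X_x$ be the indicator that the process on $\Lambda_n$
started from $x$ is alive at time $t_n$. By duality, $|\xi_{t_n}|$ has the law of
$\sum_{x\in\Lambda_n}X_x$. Put $u=n^{1/5}$. Let $Y_x$ be the indicator that some
infection path in $\Z^d$ from $(x,0)$ reaches time $u$ with fewer than $C_0u$
jumps. By \eqref{speed} and Theorem \ref{tinf} (ii),
$$|\en(Y_x)-\rho|\le C\exp(-cn^{1/10})=o(\rho).$$
The variables $Y_x$ and $Y_y$ are independent when $\|x-y\|>2C_0u$. So the
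variance of $\sum_{x\in\Lambda_n}Y_x$ is at most $Cn^du^d=o(\rho^2n^{2d})$, and
this sum divided by $\rho n^d$ tends to $1$ in probability.

If $x$ is at distance more than $C_0u+9C_0T+1$ from the complement of
$\Lambda_n$, then \eqref{speed}, \eqref{deep} and Proposition \ref{pmain} (ii)
give, for large $n$,
$$\pp(X_x\ne Y_x)\le e^{-u}+\pp^x_{\Lambda_n}(u<\tau<2^M)\le C\exp(-cn^{1/10}).$$
There are at most $Cn^{d-4/5}$ other sites. Hence
$\en\sum_x|X_x-Y_x|=o(\rho n^d)$, and (i) follows.

\medskip
We turn to (ii). The box has diameter at most $dn$, while
$\log\en(\tau_n)\ge cn^{19d/20}$. For $d\ge2$ it is therefore enough to prove the
following general result.

\begin{prop}\label{pexp}
Let $G_n=(V_n,E_n)$ be finite connected graphs with at least two vertices,
possibly with multiple edges, and let $(\lambda_n)$ stay in a compact subset of
$(0,\infty)$. Let $\tau_n$ be the extinction time of the contact process on $G_n$
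with rate $\lambda_n$, started from full occupancy. If
$$\frac{\log\en(\tau_n)}{\operatorname{diam}(G_n)+\log|E_n|}\longrightarrow\infty,$$
then $\tau_n/\en(\tau_n)$ converges in law to the exponential distribution with
mean one.
\end{prop}

\begin{proof}
As in \cite{M1,CS}, we show that a process which survives for some time
$a=o(\en(\tau_n))$ has by then coalesced with the one started from full
occupancy. For this we use a fluctuation argument in the spirit of \cite{AKN}.
We drop the index $n$. In this proof constants depend only on the compact set.

Let $h=\operatorname{diam}(G)$. In one unit of time the infection stays at a
given site, or crosses a given edge, with probability bounded below. Hence
$\pp(y\in\xi^x_h)\ge c^h$ for all $x$ and $y$. Let
$k=\lceil\en(\tau)^{1/2}\rceil$ and $a=kh$. Fix $x,y\in V$, and set
$$\kE=\{y\in\xi^x_a\},\qquad
\mathcal F=\{\xi^x_a\ne\vn,\ y\in\xi^V_a\}\setminus\kE .$$
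For $1\le j\le k$, let $\mathcal H_j$ be generated by the marks and arrows
outside the time interval $((j-1)h,jh]$. Let $\mathcal F_j\in\mathcal H_j$ be the
event that $\xi^x_{(j-1)h}\ne\vn$ and that some infection path joins
$V\times\{jh\}$ to $(y,a)$. On this event $\pp(\kE\mid\mathcal H_j)\ge c^h$.
Since $\mathcal F\subset\mathcal F_j\setminus\kE$,
\begin{equation}\label{varlow}
\en\big[\operatorname{Var}({\bf 1}(\kE)\mid\mathcal H_j)\big]
=\en\big[\pp(\kE\mid\mathcal H_j)\,{\bf 1}(\kE^c)\big]\ge c^h\,\pp(\mathcal F).
\end{equation}

The marks and arrows in $[0,a]$ form a Poisson process whose intensity $\mu$ has
total mass at most $Ca|E|$. Let $\Delta_w$ be the change in ${\bf 1}(\kE)$ when a
point $w$ is added to it. Then $\Delta_w^2=\Delta_w$ if $w$ is an arrow, and
$\Delta_w^2=-\Delta_w$ if $w$ is a recovery mark. Let $S$ be the number of arrows
minus the number of recovery marks. The Poincar\'e inequality for Poisson
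processes, applied in each time interval, and then the Mecke formula
\cite[Chapters 18 and 4]{LP}, give
$$\sum_{j=1}^k\en\big[\operatorname{Var}({\bf 1}(\kE)\mid\mathcal H_j)\big]
\le\int\en(\Delta_w^2)\,\mu(dw)=\operatorname{Cov}({\bf 1}(\kE),S)
\le C\sqrt{a|E|}.$$
We combine this with \eqref{varlow} and sum over $x$ and $y$, using
$|V|\le2|E|$. By the assumption of the proposition,
\begin{equation}\label{couple}
\pp\big(\exists x:\ \vn\ne\xi^x_a\ne\xi^V_a\big)
\le C|E|^{5/2}c^{-h}\sqrt{h/k}=o(1),
\end{equation}
and $a=o(\en(\tau))$.

Let $u\ge0$ and $v\ge a$. Compare $\xi^V$ with the process restarted from $V$ at
time $u$. If $\tau>u+a$, and the event in \eqref{couple} shifted by $u$ does not
occur, the two agree from time $u+a$ on. Therefore
\begin{equation}\label{memory}
0\le\pp(\tau>u)\pp(\tau>v)-\pp(\tau>u+v)\le\pp(u<\tau\le u+a)+o(1).
\end{equation}
The first inequality gives $\pp(\tau>2j\,\en(\tau))\le2^{-j}$ for all integers
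$j$, so the variables $\tau/\en(\tau)$ are uniformly integrable. Any
subsequential limit $X$ thus has mean one. By \eqref{memory},
$\pp(X>u+v)=\pp(X>u)\pp(X>v)$ whenever $u,v>0$ and none of $u$, $v$, $u+v$ is an
atom of $X$. By right continuity this holds for all $u,v>0$. So $X$ is
exponential with mean one.
\end{proof}

\begin{rema}
The proposition also applies to random graphs with light tailed degrees, for
which the criterion of \cite{CS} is not available. For instance, the giant
component of a supercritical Erd\H{o}s--R\'enyi graph with fixed mean degree has
diameter of order $\log n$. By \cite{NNS}, its extinction time is exponential in
$n$ as soon as $\lambda$ exceeds the survival threshold of the limiting
Galton--Watson tree. So the exponential limit law holds, conditionally on the
graph, in this whole range.
\end{rema}

\section{Extension to other models}
We end with two settings to which the arguments carry over.

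Theorem \ref{tbox} holds on the torus $(\Z/n\Z)^d$. Part (i) follows from the
fact that the torus contains $\Lambda_n$. For Part (ii), the process on the torus
started from one site is dominated by the projection of the process on $\Z^d$, as
one sees by following a single representative of each infected site. So the bound
$\pp(\tau_n>t)\le n^d\theta_\lambda(t)$ remains true.

Next, consider oriented bond percolation on $\Z^d\times\{0,1,\dots\}$, in which
$(x,u)$ is joined to $(y,u+1)$ with probability $p\in[1/(4d),1)$ whenever $x$ and
$y$ are neighbors. Sections 3 and 4 use only the Markov property, additivity, the
symmetries of $\Z^d$, Harris' inequality, Lemma \ref{ldom}, the bound
\eqref{speed} and the inequality $\pp(\|\xi_1\|\ge1)\ge2c_0$. All of these hold
for this model, and the analogue of \eqref{mf} is proved in \cite{AB}. So the
supercritical parts of Theorems \ref{tbox} and \ref{tinf} hold with
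$\delta=p-p_c$. In particular, the critical parameter of the model restricted to
a tube of width $n$ exceeds $p_c$ by at most $Cn^{-1/\kappa}$.

\end{document}
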